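\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{coro}[lemma]{Corollary}
\DeclareMathOperator{\divv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\jy}{\langle y\rangle}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Implosion in isothermal gas mixtures]{Implosion in multicomponent compressible fluids: Finite-time blow-up of strong solutions for isothermal class-one models of gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations for an isothermal mixture of $N$ gases with Fick--Onsager or Maxwell--Stefan diffusion, in a smooth bounded domain with impermeable no-slip walls and without external forces. The pressure obeys Boyle's law, and the transport coefficients are unchanged by compression, as in the kinetic theory of dilute gases. Bothe and Druet proved that strong solutions exist for short times.

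We show that they need not be global, whatever the number of species, the molar masses, the viscosities and the friction coefficients. There are smooth, strictly positive data for which all densities become infinite at a prescribed point in finite time, while the velocity stays bounded and no vacuum forms. Such data are dense in $L^2$. As a special case we obtain vacuum-free blow-up for the three-dimensional isothermal Navier--Stokes equations, whose pressure exponent $\gamma=1$ lies outside the known implosion theorems. The proof constructs a smooth self-similar solution of the isothermal Euler equations without computer assistance, and then controls the full mixture system around it.
\end{abstract}

\section{A gas mixture in a closed vessel}

The subject of this paper is the global solvability of isothermal \emph{class-one models} in classes of strong solutions. We first recall the equations in the form analysed by Bothe and Druet \cite{BD}. Their thermodynamic derivation is given in \cite{BDr}, and the kinetic background in \cite{Gio}.

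\textbf{Model for the bulk.} A mixture of $N\geq2$ species is described by the mass densities $\rho=(\rho_1,\ldots,\rho_N)\in\R^N_+=]0,\infty[^N$ and the barycentric velocity $v$. With $\varrho=\sum_i\rho_i$, and in the absence of forces and reactions,
\begin{align}
\partial_t\rho_i+\divv(\rho_i\,v+J^i)&=0\qquad(i=1,\ldots,N),\label{mass}\\
\partial_t(\varrho\,v)+\divv(\varrho\,v\otimes v-\mathbb S(\nabla v))+\nabla p&=0.\label{momentum}
\end{align}
A free energy density $h$ and an Onsager matrix $M$ determine the fluxes, the chemical potentials and the pressure:
\begin{equation}\label{closure}
J^i=-\sum_{j=1}^NM_{i,j}(\rho)\,\nabla\mu_j,\qquad\mu=\nabla h(\rho),\qquad p=\rho\cdot\mu-h(\rho).
\end{equation}
We write $1^N=(1,\ldots,1)$ and make the following assumptions.
\begin{enumerate}[(H1)]
\item $h\in C^\infty(\R^N_+)$ is a co-finite function of Legendre type with $D^2h>0$, so that $\nabla h$ is a diffeomorphism onto $\R^N$. The pressure obeys Boyle's law: $p=\pi\cdot\rho$ for some constant $\pi\in\R^N_+$.
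\item $M$ is smooth on $\R^N_+$, symmetric and positive semi-definite with kernel $\R\,1^N$, and $M(e^\phi\rho)=M(\rho)$ for all $\phi\in\R$.
\item $\mathbb S(\nabla v)=\eta\,(\nabla v+\nabla v^T)+\lambda\,\divv v\,I$ with constants $\eta>0$, $2\eta+3\lambda\geq0$.
\end{enumerate}
The main example is a mixture of ideal gases with arbitrary molecular masses, which is the first example of \cite{BD}, together with Maxwell--Stefan diffusion. Condition (H2) then says that the binary diffusivities are inversely proportional to the pressure, as kinetic theory predicts. Details and further examples are in Appendix \ref{examples}.

\textbf{Boundary conditions.} The mixture fills a bounded domain $\Omega\subset\R^3$ of class $C^\infty$ with outer normal $\nu$. We set $Q_T=\Omega\times]0,T[$ and prescribe
\begin{equation}\label{bc}
(\rho,v)|_{t=0}=(\rho^0,v^0),\qquad v=0\ \text{ and }\ \nu\cdot J^i=0\ \text{ on }\partial\Omega.
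\end{equation}

\section{Mathematical analysis: earlier work and results of this paper}

Bothe and Druet \cite{BD} proved that \eqref{mass}--\eqref{bc} has a unique strong solution for short times, for general $h$ and $M$. They also gave a continuation criterion, and they obtained solutions on long intervals for data close to an equilibrium. A Lagrangian approach to the local theory is due to Piasecki, Shibata and Zatorska \cite{PSZ}. For the Cauchy problem near constant states see \cite{Gio}.

For large data, weak solutions were constructed under additional constitutive hypotheses in \cite{DDGG,Dr}. Recently Bothe \cite{Bo1,Bo2} proved global strong solvability of the Maxwell--Stefan system at constant pressure and without flow, for three species and for additive friction coefficients. These results leave open whether viscosity and diffusion keep a compressible gas mixture smooth.

For one barotropic fluid with $p=\varrho^\gamma$, blow-up in the presence of vacuum goes back to Xin \cite{Xin}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} constructed smooth imploding Euler flows and deduced Navier--Stokes blow-up for $1<\gamma<1+2/\sqrt3$, outside a countable set. The exponents $7/5$ and $5/3$ were treated in \cite{BCG} and \cite{SWWZ}, and non-radial data on $\R^3$ and on the torus in \cite{CGSS}. The existence proofs for these profiles use computer assistance at certain steps. Extensions to degenerate viscosities and to heat conduction appear in \cite{CLZ} and \cite{GH}. All these implosion results require $\gamma>1$, and their variables degenerate at $\gamma=1$, which is the case of an isothermal gas. For the isothermal Euler equations, Jenssen and Tsikkou \cite{JT} found self-similar solutions with unbounded density and bounded velocity. They are weak solutions, not required to be smooth across the sonic sphere, whereas the passage to a viscous model needs this smoothness.

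Three things are thus needed to decide the question for \eqref{mass}--\eqref{bc}. The first is a smooth isothermal profile that concentrates fast enough to overcome dissipation. The second is control of the composition: when the molar masses differ, pressure gradients separate the species, and the mixture does not reduce to one fluid. The third is control of the flow at the wall.

\subsection{Main results}

We write $\jy=(1+|y|^2)^{1/2}$. The first theorem provides the profile.

\begin{theo}\label{PROFILE}
There are $\beta\in]1,1.09[$, $g_0\in]0,1[$, a smooth radial function $\Phi$ and a smooth field $\bU(y)=U(|y|)\,y/|y|$ on $\R^3$ such that
\begin{equation}\label{ss}
\beta+(y+\bU)\cdot\nabla\Phi+\divv\bU=0,\qquad(y+\bU)\cdot\nabla\bU+\nabla\Phi=0.
\end{equation}
Moreover $I+\nabla\bU\geq g_0\,I$, and for all $j\geq1$
\begin{equation}\label{decay}
|\Phi+\beta\ln\jy|+|\bU|\leq C,\qquad|\nabla^j\Phi|+|\nabla^j\bU|\leq C_j\,\jy^{-j}.
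\end{equation}
\end{theo}

Fix any $\rho^\infty\in\R^N_+$ and put $\varrho^\infty=\sum_i\rho^\infty_i$. We choose the unit of time so that the speed of sound in this state is one, that is, $\pi\cdot\rho^\infty=\varrho^\infty$. This does not affect (H1)--(H3).

\begin{theo}\label{MAIN}
Assume (H1)--(H3), and let $B_{2r}(x_0)\Subset\Omega$. Let $(\rho^\circ,v^\circ)\in C^\infty(\overline\Omega;\R^N_+\times\R^3)$ be equal to $(\rho^\infty,0)$ in $B_{2r}(x_0)$ and near $\partial\Omega$. Then, for every sufficiently small $T>0$, there are data $(\rho^0,v^0)\in C^\infty(\overline\Omega;\R^N_+\times\R^3)$ with the following properties.
\begin{enumerate}[(a)]
\item They agree with $(\rho^\circ,v^\circ)$ outside $B_{2r}(x_0)$. Inside this ball, $|\rho^0|\leq C_*(r/|x-x_0|)^\beta$ and $|v^0|\leq C_*$, with $C_*$ independent of $r$ and $T$.
\item The strong solution of \eqref{mass}--\eqref{bc} is smooth on $\overline\Omega\times[0,T[$. The velocity is bounded on $Q_T$, and every $\rho_i$ is bounded away from zero on $Q_T$.
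\item Put $\delta=(\beta-1)/4$, $\tau=T-t$ and $y=(x-x_0)/\tau$. For $x\in B_r(x_0)$ and $i=1,\ldots,N$,
\[
\Big|\frac{\rho_i(x,t)}{\rho_i^\infty\,(r/\tau)^\beta\,e^{\Phi(y)}}-1\Big|+|v(x,t)-\bU(y)|\leq C\,(\tau+|x-x_0|)^\delta .
\]
\end{enumerate}
In particular, $\rho_i(x_0,t)\to\infty$ like $(T-t)^{-\beta}$, and $T$ is the maximal existence time.
\end{theo}

\begin{coro}\label{CORO}
\begin{enumerate}[(a)]
\item Assume (H1)--(H3), and let $x_0\in\Omega$ and $\epsilon>0$. The smooth positive data whose solution implodes at $x_0$ before time $\epsilon$ are dense in $L^2(\Omega;\overline{\R^N_+}\times\R^3)$.
\item The Navier--Stokes equations for one gas with $p=\varrho$ and (H3) have smooth solutions in $\Omega$, with no-slip condition and $\inf_{Q_T}\varrho>0$, such that $\varrho$ blows up at a finite time $T$ while $v$ stays bounded.
\item If $\pi$ is parallel to $1^N$, as for ideal gases of equal molar mass, finite-time blow-up occurs even without the homogeneity condition in (H2).
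\end{enumerate}
\end{coro}

\begin{rem}
\begin{itemize}
\item By (a), the long-time existence theorem of \cite{BD} fails if the distance to equilibrium is measured in $L^2$.
\item For the solutions in (c), all differences $\mu_i-\mu_j$ are constant and $v$ is bounded. Hence the term $\int[\nabla v]_{C^\alpha}\,dt$ cannot be dropped from the continuation criterion of \cite[Theorem 2.1]{BD}.
\item The data are selected by adjusting finitely many parameters, and we do not claim that the blow-up is stable. Pressure-independent diffusivities combined with unequal molar masses are not covered, because diffusion then dominates near the singular point.
\end{itemize}
\end{rem}

Several ideas of the proof come from earlier work. Treating dissipation as a perturbation of an Euler implosion, and removing the unstable modes by Brouwer's theorem, is the strategy of \cite{MRRS2}. Shooting between two consecutive resonances at the sonic point, with Taylor polynomials as barriers, follows \cite{MRRS1,BCG}. Energy estimates for the full tensor of derivatives around a truncated profile are used in \cite{CGSS}, and weighted Sobolev norms in \cite{CCSV}. The symmetric form of the mixture equations is classical \cite{KS,Gio}.

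\subsection{Organisation of the paper}

Section \ref{variables} rewrites the equations and records the local theory. Section \ref{profile} proves Theorem \ref{PROFILE}. In Section \ref{technique} we introduce the weighted norms and the equation for the perturbation. The linearised problem is estimated in Section \ref{linear} and the nonlinear one in Section \ref{nonlinear}. Section \ref{final} proves Theorem \ref{MAIN} and the corollary. Two technical proofs are postponed to Appendices \ref{taylorproof} and \ref{localproof}.

\section{Two changes of variables}\label{variables}

Let $h^*$ be the convex conjugate of $h$, so that $\rho=\nabla h^*(\mu)$ and $p=h^*(\mu)$. Differentiating the formula for $p$ in \eqref{closure} gives $D^2h(\rho)\,\rho=\pi$. Hence $\nabla h(e^\phi\rho)=\nabla h(\rho)+\phi\,\pi$, and therefore
\begin{equation}\label{boyle}
\nabla h^*(\mu+\phi\,\pi)=e^\phi\,\nabla h^*(\mu),\qquad D^2h^*(\mu)\,\pi=\rho.
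\end{equation}
We use the unconstrained unknown $Z=(\mu-\mu^\infty,v)\in\R^{N+3}$, where $\mu^\infty=\nabla h(\rho^\infty)$. With summation over $i,j=1,2,3$, equations \eqref{mass}--\eqref{closure} become
\begin{equation}\label{symm}
\partial_tZ+v\cdot\nabla Z+A^j(Z)\,\partial_jZ=p^{-1}\,\Sigma(Z)^{-1}\,\partial_i\big(B^{ij}(Z)\,\partial_jZ\big),
\end{equation}
where
\begin{gather*}
\Sigma=p^{-1}\operatorname{diag}(D^2h^*,\varrho\,I),\qquad A^j\partial_jZ=\Big(\pi\,\divv v,\ \varrho^{-1}\sum_{n=1}^N\rho_n\nabla\mu_n\Big),\\
B^{ij}\partial_jZ=\big(M\,\partial_i\mu,\ \eta\,\partial_iv+(\eta+\lambda)\,e_i\,\divv v\big).
\end{gather*}
The matrix $\Sigma$ is positive definite, and the $\Sigma A^j$ are symmetric by \eqref{boyle}. Let $\mathbb P$ be the orthogonal projection onto $\{1^N\}^\perp\times\R^3$. It is independent of $Z$, and
\begin{equation}\label{coercive}
B^{ij}=\mathbb P\,B^{ij}\,\mathbb P,\qquad B^{ij}(Z)\,Y_j\cdot Y_i\geq c\sum_i|\mathbb PY_i|^2,
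\end{equation}
with $c>0$ uniform for bounded $Z$. By \eqref{boyle} and (H2), every vector $\bar Z=(\bar\phi\,\pi,\bar v)$ satisfies
\begin{equation}\label{invariance}
(\Sigma,A^j,B^{ij})(\bar Z+z)=(\Sigma,A^j,B^{ij})(z),\qquad p(\bar Z+z)=e^{\bar\phi}\,p(z).
\end{equation}
So compression leaves the matrices unchanged and multiplies the prefactor of the dissipation by $e^{-\bar\phi}$. The left-hand side of \eqref{symm} vanishes on $\bar Z$ exactly if $(e^{\bar\phi},\bar v)$ solves the isothermal Euler equations with unit speed of sound.

Near the wall we use the variables of \cite[Sections 3--5]{BD}. Let $q_n=(\mu_n-\mu_n^\infty)-(\mu_N-\mu_N^\infty)$ for $n<N$, and put $u=(q,v)$ and $\sigma=\ln(\varrho/\varrho^\infty)$. The map $Z\mapsto(\sigma,u)$ is a smooth diffeomorphism of $\R^{N+3}$ that fixes $0$. The problem reads
\begin{equation}\label{normal}
\partial_t\sigma+v\cdot\nabla\sigma+\divv v=0,\qquad\partial_tu-\mathcal M(Z)\nabla^2u=\mathcal F(Z,\nabla Z),
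\end{equation}
with $\nu\cdot\nabla q=0$ and $v=0$ on $\partial\Omega$. Here $\mathcal M\nabla^2u=(R_q^{-1}\widetilde M\,\Delta q,\ \varrho^{-1}\divv\mathbb S(\nabla v))$, and the matrices $R_q$, $\widetilde M$ are symmetric and positive definite. The term $\mathcal F$ is a polynomial of degree at most two in $\nabla Z$ with smooth coefficients. It vanishes for $\nabla Z=0$ and is affine in $\nabla\sigma$.

We quote \cite[Theorem 4.3 and Proposition 8.3]{BD} with Lebesgue exponent $6$. If $\sigma^0\in W^{1,6}(\Omega)$, and $u^0\in W^{5/3}_6(\Omega)$ satisfies the boundary conditions, then \eqref{normal} has a unique solution on some interval $[0,t_0]$ in the class
\[
\mathcal X_{t_0}:\qquad u\in W^{2,1}_6(Q_{t_0}),\qquad\sigma,\nabla\sigma,\partial_t\sigma\in C([0,t_0];L^6(\Omega)).
\]
The time $t_0$ and a bound for the solution in this class depend only on the norms of the data. In Appendix \ref{localproof} we deduce the following.

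\begin{lemma}\label{local}
Consider data $Z^0\in C^\infty(\overline\Omega)$ that vanish in a fixed neighbourhood of $\partial\Omega$.
\begin{enumerate}[(a)]
\item The maximal strong solution is smooth on $\overline\Omega\times[0,T_{\max}[$. If $T_{\max}<\infty$, then $\|Z(t)\|_{C^2(\overline\Omega)}$ is unbounded.
\item If $t_1<T_{\max}$ and such data converge to $Z^0$ in $C^\infty(\overline\Omega)$, then the corresponding solutions eventually exist on $[0,t_1]$ and converge to $Z$ in $C^\infty(\overline{Q_{t_1}})$.
\end{enumerate}
\end{lemma}

\section{Construction of the self-similar profile}\label{profile}

In this section $y\geq0$ is the radial variable. Put $W=y+U$ and $k=1-\beta/2$. Then \eqref{ss} is equivalent to
\begin{equation}\label{Wode}
(W^2-1)(W'-1)=2\,(W/y-k),\qquad\Phi'=-W\,(W'-1).
\end{equation}
The difficulty is to pass smoothly through the sonic point $W=1$, $y=1/k$.

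\subsection{Reduction to one equation}

We introduce a parameter $\Lambda\in[6,7]$ and set
\[
\kappa=\sqrt{\Lambda+1},\qquad a=\frac1{\kappa^2-\kappa+1},\qquad k=\kappa\,a,\qquad b=\kappa^2a.
\]
Then $a+b=1+k$, $ab=k^2$ and $b-a=\Lambda a$. Both $a$ and $k$ decrease with $\Lambda$, and
\begin{equation}\label{ranges}
0.162\leq a\leq0.187,\qquad0.458\leq k\leq0.495,\qquad b\geq1.29.
\end{equation}
In particular $1<\beta<1.09$.

We regard the slope $g=W'$ as a function of $\xi=1-W^2$. The first equation in \eqref{Wode} says that $W/y$ equals $w:=k+\xi(1-g)/2$. This leads to
\begin{equation}\label{gode}
\mathcal N[g]:=\xi(1-\xi)\,g\,g'-F(\xi,g)=0,
\end{equation}
where
\begin{align*}
F(\xi,g)&=(1-\xi)\,g\,(1-g)+w\,(g-w)\\
&=(g-a)(b-g)-\xi(1-g)(k+g/2)-\tfrac14\xi^2(1-g)^2.
\end{align*}
Since $2w'=1-g-\xi g'$, an equivalent form is
\begin{equation}\label{wode}
2(1-\xi)\,g\,w'=w\,(w-g).
\end{equation}
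Conversely, let $g$ solve \eqref{gode} with $g>0$ and $w>0$, and define
\begin{equation}\label{yofW}
y=W/w(1-W^2).
\end{equation}
Then \eqref{wode} gives $dy/dW=1/g$, so the inverse function solves \eqref{Wode}. The centre corresponds to $\xi=1$, the sonic point to $\xi=0$, and infinity to $\xi=-\infty$.

Let $g=a+\sum_{j\geq1}u_j\xi^j$ be a formal series, and write $(g-a)^2=\sum_nV_n\xi^n$. We abbreviate
\begin{gather*}
\alpha=\tfrac12(1-a),\qquad s_1=(1-a)(k+\tfrac a2),\qquad d_j=a(\Lambda-j),\qquad c_j=aj+k-\tfrac12,\\
H_n(\xi)=1+\tfrac n2-\tfrac{n+1}2\,\xi+\tfrac14\,\xi^2.
\end{gather*}
Substitution into \eqref{gode} gives
\begin{equation}\label{expansion}
\mathcal N[g]=s_1\xi+\alpha^2\xi^2-\sum_ju_j\xi^j\,(d_j+c_{j+1}\xi+\alpha\xi^2)+\sum_nV_n\,\xi^n\,H_n(\xi).
\end{equation}
Thus \eqref{gode} is equivalent to a recursion $d_ju_j=s_j$, in which $s_j$ depends only on $\Lambda$ and $u_1,\ldots,u_{j-1}$. Let $P_j=a+u_1\xi+\ldots+u_j\xi^j$, so that $\mathcal N[P_j]=s_{j+1}\xi^{j+1}+O(\xi^{j+2})$. The polynomial $P_5$ depends continuously on $\Lambda\in[6,7]$, and $P_6$ on $\Lambda\in]6,7]$. All the arithmetic needed in this paper is contained in the next lemma, which is proved in Appendix \ref{taylorproof}.

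\begin{lemma}\label{taylor}
We have $s_6>0$ for $\Lambda\in[6,7]$. For $\Lambda\in]6,7]$ we have $s_7>0$, and there is $\xi_1\in]-\frac14,0[$ such that
\[
P_6'(\xi_1)=0,\qquad0<P_6<a\ \text{ and }\ \mathcal N[P_6]<0\ \text{ on }[\xi_1,0[.
\]
\end{lemma}

We also use the theorem of Briot and Bouquet \cite[Chapter 11]{Hil}. If $G$ is analytic, $G(0,0)=0$, and $G_f(0,0)$ is not a positive integer, then $tf'=G(t,f)$ has a unique analytic solution near $0$ with $f(0)=0$. This solution depends continuously on parameters.

\subsection{The subsonic region}

\begin{lemma}\label{subsonic}
For some $\Lambda\in]6,7[$, equation \eqref{gode} has a solution that is analytic in a neighbourhood of $[0,1]$, with $g(0)=a$ and $a\leq g<1$ on $[0,1]$.
\end{lemma}

\begin{proof}
Let $g_*=(1+2k)/3<0.664$. We have $F_g(1,g_*)=\frac32g_*$ and
\[
F(\xi,g_*)=(1-\xi)(1-g_*)(g_*+w/2).
\]
At $\xi=1$ the Briot--Bouquet exponent is therefore $-\frac32$. For each $\Lambda\in[6,7]$ we obtain an analytic solution with $g(1)=g_*$ and $g'(1)=\frac35(1-g_*)>0$. For $0<\xi<1$ we have $F(\xi,g_*)>0>F(\xi,a)$. Hence the solution extends to $]0,1[$ with $a<g<g_*$, and it depends continuously on $\Lambda$.

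On $]0,\frac12]$, equation \eqref{gode} and $(b-g)/g\geq0.9$ give $\xi(g-a)'\geq0.9\,(g-a)-C\xi$. Integrating towards $\xi=0$, we find $0<g-a\leq C\xi^{1/2}$, uniformly in $\Lambda$.

For $j=5,6$, the difference $e_j=g-P_j$ solves $\xi e_j'=\Lambda_je_j-f_j$, where
\begin{align*}
\Lambda_j&=\frac{F_g(\xi,\frac12(g+P_j))-\xi(1-\xi)P_j'}{(1-\xi)\,g}=\Lambda+O(\xi^{1/2}),\\
f_j&=\frac{\mathcal N[P_j]}{(1-\xi)\,g}=\xi^{j+1}\Big(\frac{s_{j+1}}a+O(\xi^{1/2})\Big).
\end{align*}
The remainders are uniform on $[6,7]$ for $j=5$, and on compact subsets of $]6,7]$ for $j=6$. Put $E_j=\xi^\Lambda\exp\int_0^\xi(\Lambda_j-\Lambda)\,d\theta/\theta=\xi^\Lambda(1+O(\xi^{1/2}))$. Then
\begin{equation}\label{voc}
\frac{e_j}{E_j}(\xi)=\frac{e_j}{E_j}(\tfrac12)+\int_\xi^{1/2}\frac{f_j(\theta)}{\theta\,E_j(\theta)}\,d\theta.
\end{equation}
With $j=6$, this shows that $\Gamma(\Lambda)=\lim_{\xi\downarrow0}\xi^{-\Lambda}e_6(\xi)$ exists and is continuous on $]6,7[$. It also shows that
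\[
\Gamma(\Lambda)=\frac{2^{\Lambda-7}s_7}{a\,(7-\Lambda)}+O(1)\to+\infty\qquad\text{as }\Lambda\uparrow7.
\]
For $6<\Lambda<6.25$ we use \eqref{voc} with $j=5$. Since $u_6=s_6/(a(\Lambda-6))$, it gives
\[
e_5/E_5=u_6\,(\xi^{6-\Lambda}-2^{\Lambda-6})+O(1),
\]
uniformly in $\xi$ and $\Lambda$. As $e_6=e_5-u_6\xi^6$ and $\xi^{6.5-\Lambda}\to0$, we conclude that
\[
\Gamma(\Lambda)=-2^{\Lambda-6}u_6+O(1)\to-\infty\qquad\text{as }\Lambda\downarrow6.
\]

We fix a zero $\Lambda\in]6,7[$ of $\Gamma$. The Briot--Bouquet exponent at $\xi=0$ is $\Lambda$, so there is an analytic solution $\tilde g=P_6+O(\xi^7)$ near $0$. The difference $e=g-\tilde g$ is $o(\xi^\Lambda)$ and solves a homogeneous equation $\xi e'=(\Lambda+O(\xi^{1/2}))\,e$. Hence $e=0$.
\end{proof}

\subsection{The supersonic region}

\begin{lemma}\label{supersonic}
The solution of Lemma \ref{subsonic} extends analytically to $]-\infty,1]$. There $w>0$ and $g_0\leq g\leq2$, where $g_0=P_6(\xi_1)\in]0,a[$.
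\end{lemma}

\begin{proof}
Consider the maximal interval $]\xi_-,1]$ on which $g$ exists and is positive. By \eqref{wode}, $w$ cannot vanish there. Thus \eqref{yofW} defines an increasing function, equal to $1/k$ at $W=1$. For $W>1$ it follows that $w\leq kW$, and so
\[
g=1+\frac{2(w-k)}{W^2-1}\leq1+k.
\]
It remains to prove the lower bound, which then forces $\xi_-=-\infty$.

Since $u_7=s_7/d_7<0$, we have $g>P_6$ for small negative $\xi$. Suppose that $\xi\in[\xi_1,0[$ is the largest point with $g=P_6$. There
\[
\xi(1-\xi)\,g\,(g-P_6)'=-\mathcal N[P_6]>0,
\]
so $(g-P_6)'<0$, which is impossible. Hence $g>P_6$ on $[\xi_1,0[$. We take for $\xi_1$ the largest negative zero of $P_6'$, so that $P_6\geq g_0$ on this interval.

Next, $F(\xi_1,g_0)=-\mathcal N[P_6](\xi_1)>0$. Suppose that $\xi_2<\xi_1$ is the largest point with $g=g_0$. The function $k+\xi(1-g_0)/2$ is increasing, and at $\xi_2$ it equals $w(\xi_2)>0$. Therefore
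\[
\partial_\xi F(\xi,g_0)=-(1-g_0)\big(k+\tfrac12\xi(1-g_0)+\tfrac12g_0\big)<0\qquad\text{on }[\xi_2,\xi_1].
\]
So $F(\xi_2,g_0)>0$, and \eqref{gode} gives $g'(\xi_2)<0$. This is again impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PROFILE}]
By Lemma \ref{supersonic}, formula \eqref{yofW} defines an odd analytic diffeomorphism of $\R$. Its inverse $W$ solves \eqref{Wode} and satisfies $g_0\leq W'\leq2$. Then $U=W-y$ is odd, and the function $\Phi$ with $\Phi(0)=0$ given by \eqref{Wode} is even. Hence both define smooth objects on $\R^3$. The symmetric matrix $I+\nabla\bU$ has the eigenvalues $W'$ and $W/y$, which are at least $g_0$.

For large $y$, \eqref{Wode} gives $U'=2(W/y-k)/(W^2-1)=O(y^{-2})$, so $U$ is bounded. Repeated differentiation gives $U^{(j)}=O(y^{-1-j})$. Finally $\Phi'=-WU'=-\beta/y+O(y^{-2})$ and $\Phi^{(j)}=O(y^{-j})$. This proves \eqref{decay}.
\end{proof}

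\section{Technicalities}\label{technique}

From now on $x_0=0$, $0<T\leq1$ and $\tau=T-t$.

\subsection{Weighted norms}

Let $L\geq1$ be a constant, to be fixed in Lemma \ref{damping}, and set
\[
\omega=L\tau+(\tau^2+|x|^2)^{1/2}.
\]
Then $\omega\simeq\tau+|x|$, $|\nabla\omega|\leq1$ and $\partial_t\omega\leq-L$. On $\Omega$ or $\R^3$ we define the time-dependent norms
\[
[f]_{j,\alpha}=\|\omega^{j-\alpha-3/2}\,\nabla^jf\|_{L^2},\qquad\|f\|_{\ell,\alpha}^2=\sum_{j\leq\ell}[f]_{j,\alpha}^2.
\]
Here $\nabla^jf$ is the full tensor of derivatives of order $j$. With constants independent of $\tau$,
\begin{align}
|\nabla^jf|&\leq C\,\omega^{\alpha-j}\,\|f\|_{j+2,\alpha},\label{sob}\\
\|f\|_{\ell-1,\alpha}&\leq\epsilon\,[f]_{\ell,\alpha}+C_\epsilon\,[f]_{0,\alpha},\label{interp}\\
\|f\|_{\ell,\alpha'}&\leq\tau^{\alpha-\alpha'}\,\|f\|_{\ell,\alpha}\qquad\text{for }\alpha'\geq\alpha.\label{shift}
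\end{align}
The last inequality holds because $\omega\geq\tau$. The first two are the usual Sobolev and interpolation inequalities, applied after rescaling on $B_\tau$ and on dyadic annuli, and directly on $\Omega\setminus B_r$. On each of these sets $\omega$ is comparable to a constant. Note also that $\int_\Omega\omega^{\epsilon-3}\,dx\leq C_\epsilon$ for $\epsilon>0$.

\subsection{The equation for the perturbation}

By \eqref{ss}, the field
\[
Z^*=(\phi^*\pi,v^*),\qquad\phi^*=\beta\ln(r/\tau)+\Phi(x/\tau),\qquad v^*=\bU(x/\tau),
\]
annihilates the left-hand side of \eqref{symm}. Fix $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and put $\bar Z=(\bar\phi\,\pi,\bar v)=\chi(x/r)\,Z^*$. From \eqref{decay} we obtain, on $\Omega$,
\begin{equation}\label{background}
|\bar v|\leq C,\qquad e^{-\bar\phi}\simeq\omega^\beta,\qquad|\nabla^j\bar Z|\leq C_j\,\omega^{-j}\quad(j\geq1).
\end{equation}
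The residual $\mathcal E=\partial_t\bar Z+\bar v\cdot\nabla\bar Z+A^j(0)\partial_j\bar Z$ is supported in $r\leq|x|\leq2r$. All its spatial derivatives are bounded uniformly in $\tau$.

Write $Z=\bar Z+z$ with $z=(z^\mu,z^v)$. By \eqref{invariance}, equation \eqref{symm} becomes
\begin{equation}\label{pert}
\partial_tz+\bar v\cdot\nabla z+A^j(0)\,\partial_jz+\bar Dz=\mathcal Q+\mathcal V-\mathcal E,
\end{equation}
where
\begin{align*}
\bar Dz&=z^v\cdot\nabla\bar Z+(DA^j(0)z)\,\partial_j\bar Z,\\
\mathcal Q&=-z^v\cdot\nabla z-(A^j(z)-A^j(0))\,\partial_jz-(A^j(z)-A^j(0)-DA^j(0)z)\,\partial_j\bar Z,\\
\mathcal V&=G\,\partial_i(B^{ij}(z)\,\partial_jZ),\qquad G=e^{-\bar\phi}\,p(z)^{-1}\,\Sigma(z)^{-1}.
\end{align*}
The Euler terms are of size $\omega^{-1}$, while $\mathcal V$ is of size $\omega^{\beta-2}$. This is where $\beta>1$ enters.

\section{Estimates for the linearised problem}\label{linear}

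On $\R^3$ we consider the symmetric hyperbolic operator
\[
\mathbb Lz=\partial_tz+v^*\cdot\nabla z+A^j(0)\,\partial_jz+D^*z,
\]
where $D^*$ is $\bar D$ with $Z^*$ in place of $\bar Z$. If $\mathbb Lz=0$, then $Y=\nabla^\ell z$ satisfies an equation of the form
\begin{equation}\label{Yeq}
\partial_tY+(v_j+A^j)\,\partial_jY+\mathcal CY=R,
\end{equation}
with $v=v^*$ and $A^j=A^j(0)$. The term $\mathcal CY$ consists of $D^*Y$ and of the $\ell$ terms in which exactly one derivative falls on $v^*$. The remainder obeys
\begin{equation}\label{R1}
|R|\leq C\sum_{j<\ell}\omega^{j-\ell-1}\,|\nabla^jz|.
\end{equation}
Suppose that $Y$ solves any equation \eqref{Yeq} with $\Sigma$ and $\Sigma A^j$ symmetric. For a weight $\Theta$ such that $\Theta Y$ has compact support, integration by parts gives
\begin{equation}\label{identity}
\begin{gathered}
\frac12\frac d{dt}\int\Theta\,\Sigma Y\cdot Y=\int\mathcal HY\cdot Y+\int\Theta\,\Sigma R\cdot Y,\\
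\mathcal H=\tfrac12\partial_t(\Theta\Sigma)+\tfrac12\partial_j\big(\Theta\Sigma(v_j+A^j)\big)-\Theta\Sigma\,\mathcal C.
\end{gathered}
\end{equation}
Let $\mathcal H_0$ denote $\mathcal H$ for the operator $\mathbb L$, with $\Sigma=\Sigma(0)$ and $\Theta=\omega^{2\ell-2\alpha-3}$.

\begin{lemma}\label{damping}
There are $L\geq1$ and $\ell_0\geq5$ such that $\mathcal H_0Y\cdot Y\leq-\Theta\,\omega^{-1}|Y|^2$ for all $\ell\geq\ell_0$ and $\alpha\in[0,1]$.
\end{lemma}

\begin{proof}
Let $y=x/\tau$, so that $\omega=\tau(L+\jy)$, and let $\lambda_*(y)$ be the least eigenvalue of $\nabla\bU(y)$. The terms containing $\nabla v^*$ act on the derivative indices of $Y$, and so they commute with $\Sigma(0)$. With constants $C_1,C_2$ independent of $L$ and $\ell$, we obtain
\[
\mathcal H_0Y\cdot Y\leq\frac\Theta\tau\Big(-\big(\ell-\alpha-\tfrac32\big)\frac{L-C_1}{L+\jy}-\ell\,\lambda_*+\frac{C_2}\jy\Big)\,\Sigma(0)Y\cdot Y.
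\]
By Theorem \ref{PROFILE}, $\lambda_*\geq\max\{g_0-1,-C_3/\jy\}$. We claim that, for $L$ large,
\[
\frac{L-C_1}{L+\jy}+\lambda_*\geq\frac{g_0}{2\jy}.
\]
Put $y_0=4C_3+4$ and let $L\geq\max\{2C_1,y_0\}$. If $\jy\geq y_0$, the first term is at least $\frac14\min\{1,L/\jy\}\geq(C_3+1)/\jy$. If $\jy\leq y_0$, it is at least $1-g_0/2$ once $L$ is large. This proves the claim.

With $L$ so fixed, the bracket is at most $(-\ell g_0/2+3L+C_2)/\jy$. Since $\omega\geq\tau\jy$, it suffices to take $\ell$ large.
\end{proof}

We fix an odd integer $\ell\geq\ell_0+2$ and the exponents $\delta=(\beta-1)/4$, $\delta_1=3\delta/2$. In the variables $s=-\ln\tau$, $y=x/\tau$, the function $\zeta(y,s)=z(x,t)$ satisfies
\[
\tau\,\mathbb Lz=\partial_s\zeta-\mathcal L\zeta,
\]
with an operator $\mathcal L$ independent of $s$. Let $X$ be the completion of $C_c^\infty(\R^3;\R^{N+3})$ for the Hilbert norm
\begin{equation}\label{Xnorm}
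\|\zeta\|_X^2=\sum_{j\leq\ell-2}\int(L+\jy)^{2j-2\delta_1-3}\,|\nabla^j\zeta|^2\,dy=\tau^{2\delta_1}\,\|z\|^2_{\ell-2,\delta_1}.
\end{equation}

\begin{prop}\label{split}
The equation $\partial_s\zeta=\mathcal L\zeta$ defines a strongly continuous semigroup on $X$. There are $\delta_2\in]\delta,\delta_1[$, $\epsilon_0>0$, a finite-rank projection $\Pi$ commuting with the semigroup, and a scalar product on $X_u=\Pi X$, such that
\[
\|e^{s\mathcal L}(I-\Pi)\|\leq C\,e^{-\delta_2s},\qquad(\mathcal L\zeta,\zeta)_u\geq(\epsilon_0-\delta_2)\,|\zeta|_u^2\quad\text{for }\zeta\in X_u.
\]
Moreover, there is a linear map $E:X_u\to C_c^\infty(\R^3;\R^{N+3})$ with $\Pi E=\operatorname{id}$.
\end{prop}

\begin{proof}
For data in $C_c^\infty$, the equation $\mathbb Lz=0$ has a smooth solution with compact support in space. We apply \eqref{identity} at the order $\ell-2$ with $\alpha=\delta_1$. By \eqref{R1} and \eqref{interp}, the last term there is at most
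\begin{equation}\label{absorb}
C\,\|z\|_{\ell-3,\alpha+1/2}\,[z]_{\ell-2,\alpha+1/2}\leq[z]_{\ell-2,\alpha+1/2}^2+C\,[z]_{0,\alpha+1/2}^2.
\end{equation}
Lemma \ref{damping} absorbs the first term on the right. At the order zero, the right-hand side of \eqref{identity} is directly bounded by $C[z]^2_{0,\alpha+1/2}$. By \eqref{interp}, the sum of these two energies defines a Hilbert norm $\|\cdot\|_*$ equivalent to $\|\cdot\|_X$, and we have shown that
\begin{equation}\label{LY}
\frac d{ds}\big(e^{2\delta_1s}\|\zeta\|_*^2\big)\leq C\,e^{2\delta_1s}\,\|\zeta\|_{X_0}^2,\qquad\|\zeta\|_{X_0}=\|\jy^{-\delta_1-2}\zeta\|_{L^2}.
\end{equation}
By Gronwall's lemma and density, the solution operators extend to a strongly continuous semigroup on $X$. The integrated form of \eqref{LY} remains valid for it.

The embedding $X\subset X_0$ is compact, by Rellich's theorem and the additional decay of the weight. If $\|\zeta_n\|_*=1$ and $\zeta_n\rightharpoonup0$, then \eqref{LY} and dominated convergence give $\limsup\|e^{\mathcal L}\zeta_n\|_*\leq e^{-\delta_1}$. Apply this to vectors orthogonal to the first $n$ elements of an orthonormal basis. It follows that the distance from $e^{\mathcal L}$ to the finite-rank operators is at most $e^{-\delta_1}$. Outside the closed disc of this radius, the spectrum of $e^{\mathcal L}$ therefore consists of isolated eigenvalues of finite algebraic multiplicity.

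Choose $\delta_2\in]\delta,\delta_1[$ such that no eigenvalue has modulus $e^{-\delta_2}$. Let $\Pi$ be the Riesz projection for the exterior of that circle. It is real and commutes with the semigroup, and the spectral radius formula gives the bound on $(I-\Pi)X$. On $X_u$ the eigenvalues of $\mathcal L$ have real part larger than $-\delta_2$, so a suitable scalar product exists. Finally, $\Pi C_c^\infty$ is dense in the finite-dimensional space $X_u$, hence equal to it. This yields $E$.
\end{proof}

\section{Estimates for the nonlinear problem}\label{nonlinear}

Let $Z^\circ=(\nabla h(\rho^\circ)-\mu^\infty,v^\circ)$, which vanishes in $B_{2r}$ and near $\partial\Omega$. We consider the initial values
\begin{equation}\label{data}
z(x,0)=Z^\circ(x)+(E\zeta_0)(x/T),\qquad\zeta_0\in X_u,\quad|\zeta_0|_u\leq T^{\delta_2}.
\end{equation}
We take $T$ so small that the second term is supported in $B_{r/2}$ and bounded by $1$. Its norm $\|\cdot\|_{\ell,\delta}$ is $O(T^{\delta_2-\delta})$. Let $\chi_1=\chi(2x/r)$ and $\zeta(y,s)=(\chi_1z)(x,t)$. At $t=0$ we then have $\Pi\zeta=\zeta_0$.

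\begin{prop}\label{bootstrap}
There are $K>0$ and $T_0>0$ with the following property. Let $T\leq T_0$, and suppose that the solution with data \eqref{data} exists on $[0,t_1]$, $t_1<T$, and satisfies there
\begin{equation}\label{boot}
\|z\|_{\ell,\delta}\leq K,\qquad|\Pi\zeta|_u\leq\tau^{\delta_2}.
\end{equation}
Then $\|z\|_{\ell,\delta}\leq K/2$ on $[0,t_1]$. At every time in $[0,t_1]$ at which $|\Pi\zeta|_u=\tau^{\delta_2}$, we have $\frac d{dt}(\tau^{-\delta_2}|\Pi\zeta|_u)>0$.
\end{prop}

The proof occupies the rest of the section. Constants $C$ may depend on $K$, $r$ and $Z^\circ$, but not on $T$, $t_1$ or $\zeta_0$. Constants $C_0$ are independent of $K$ as well.

\subsection{Products and source terms}

By \eqref{sob}, $|\nabla^jz|\leq C\omega^{\delta-j}$ for $j\leq\ell-2$. Consider a product of $n\geq1$ factors $\nabla^{j_i}z$ with all $j_i\leq\ell$ and $J=\sum j_i\leq\ell+2$. At most one factor has order larger than $\ell-2$. Estimating the others pointwise, we get
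\begin{equation}\label{product}
\Big\|\omega^{J-n\delta-3/2}\prod_i\nabla^{j_i}z\Big\|_{L^2(\Omega)}\leq C.
\end{equation}
Each term of $\nabla^j\mathcal Q$ contains at least two such factors. Each term of $\nabla^j\mathcal V$ is either bounded by $C\omega^{\beta-2-j}$, or is a product as in \eqref{product} with a coefficient bounded by $C\omega^{\beta-2-j+J}$. Since $\beta-2=4\delta-1$, it follows that
\begin{equation}\label{sources}
\|\mathcal Q\|_{\ell-2,2\delta-1}+\|\mathcal V\|_{\ell-2,2\delta-1}+\|\mathcal E\|_{\ell-2,2\delta-1}\leq C.
\end{equation}
Now \eqref{pert} gives $|\partial_tz|\leq C\omega^{\delta-1}$. Thus, for small $T$,
\begin{equation}\label{sup}
\|z(t)\|_{L^\infty(\Omega)}\leq\|Z^\circ\|_{L^\infty}+2,\qquad|z(x,t)-z(x,0)|\leq CT\quad\text{for }|x|\geq r.
\end{equation}

\subsection{Decay near the singular point}

On the support of $\chi_1$ we have $\bar Z=Z^*$ and $\mathcal E=0$. Hence
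\[
\mathbb L(\chi_1z)=f:=\chi_1(\mathcal Q+\mathcal V)+\partial_j\chi_1\,(v_j^*+A^j(0))\,z,\qquad\|f\|_{\ell-2,2\delta-1}\leq C.
\]
By \eqref{shift} and \eqref{Xnorm},
\[
\partial_s\zeta=\mathcal L\zeta+\tau f,\qquad\|\tau f\|_X\leq C\,\tau^{2\delta}=C\,e^{-2\delta s}.
\]
Recall that $\delta_2<2\delta$. At a time at which $|\Pi\zeta|_u=e^{-\delta_2s}$, Proposition \ref{split} gives
\[
\frac12\frac d{ds}\big(e^{2\delta_2s}|\Pi\zeta|_u^2\big)\geq\epsilon_0-C\,T^{2\delta-\delta_2}.
\]
This is positive for small $T$, which proves the second assertion.

Duhamel's formula yields $\|(I-\Pi)\zeta\|_X\leq Ce^{-\delta_2s}$. Together with \eqref{boot}, this gives $\|\chi_1z\|_{\ell-2,\delta_1}\leq C\tau^{\delta_2-\delta_1}$. We apply \eqref{shift} to $\chi_1z$, and \eqref{boot} in the region $|x|\geq r/2$, where $\omega\simeq1$. With $\epsilon_1=2(\delta_2-\delta)\in]0,\delta[$ we obtain
\begin{equation}\label{core}
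\|z\|_{1,\delta+1/2}^2\leq C\,\tau^{\epsilon_1-1}.
\end{equation}
Next, $|\partial_tz|\leq C(|\nabla z|+|z|/\omega)+|\mathcal Q+\mathcal V-\mathcal E|$. Therefore \eqref{sources}, \eqref{shift} and \eqref{core} imply
\begin{equation}\label{zero}
\frac d{dt}[z]_{0,\delta}^2\leq C\,\|z\|^2_{1,\delta+1/2}+C\,\tau^{\delta-1}\leq C\,\tau^{\epsilon_1-1}.
\end{equation}

\subsection{The highest derivatives in the interior}

Let $\Omega_d=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<d\}$. Fix a small $d>0$ such that $\Omega_{3d}$ is disjoint from $B_{2r}$ and from the support of $Z^\circ$. Take $\chi_2\in C_c^\infty(\Omega;[0,1])$ with $\chi_2=1$ outside $\Omega_d$, and let $\Theta=\omega^{2\ell-2\delta-3}$.

Applying $\nabla^\ell$ to \eqref{pert}, we find that $Y=\nabla^\ell z$ solves \eqref{Yeq} with the full coefficients $v$ and $A^j(z)$. The matrix $\mathcal C$ is now built from $\bar Z$, and
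\[
R=R_1+R_2+\nabla^\ell\mathcal V.
\]
Here $R_1$ obeys \eqref{R1}. The term $R_2$ consists of $-\nabla^\ell\mathcal E$ and of products containing at least two factors $\nabla^jz$, all with $j\leq\ell$. We use \eqref{identity} with $\Sigma=\Sigma(z)$ and the weight $\chi_2^2\Theta$, and estimate the four resulting terms.

In $B_r$ we have $\mathcal H=\mathcal H_0+O(\Theta\omega^{\delta-1})$, because $|z|\leq C\omega^\delta$ and $|\partial_tz|+|\nabla z|\leq C\omega^{\delta-1}$. Outside $B_r$, the matrix $\mathcal H$ is bounded and $\omega\simeq1$. Lemma \ref{damping} thus gives
\[
\int\mathcal HY\cdot Y\leq-[z]^2_{\ell,\delta+1/2}+C\,\tau^{\delta-1}.
\]
As in \eqref{absorb}, the contribution of $R_1$ is at most $[z]^2_{\ell,\delta+1/2}+C[z]^2_{0,\delta+1/2}$. By \eqref{product}, $\|\omega^{\ell+1-2\delta-3/2}R_2\|_{L^2}\leq C$, so the contribution of $R_2$ is at most $C\tau^{\delta-1}$.

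It remains to treat $\nabla^\ell\mathcal V$, which contains derivatives of order higher than $\ell$. Put $Y'=\mathbb P\nabla^{\ell+1}z$. By \eqref{coercive} and Leibniz' rule,
\begin{align*}
\nabla^\ell(B^{ij}\partial_jZ)&=B^{ij}\partial_jY+R_3^i,\qquad R_3^i=\mathbb PR_3^i,\\
\nabla^\ell\mathcal V&=G\,\partial_i(B^{ij}\partial_jY+R_3^i)+O\big(\omega^{\beta-1}(|Y'|+|R_4|)\big).
\end{align*}
Each term of $R_3$ and $R_4$ is either bounded by $C\omega^{-\ell-1}$, or is a product as in \eqref{product} with a coefficient bounded by $C\omega^{J-\ell-1}$. The function $\mathcal R=|R_3|+|R_4|+\omega^{-1}|Y|$ therefore satisfies
\[
\int\Theta\,\omega^\beta\,\mathcal R^2\leq C\int_\Omega\omega^{2\delta-4}\,dx+C\,\tau^{\beta-2}\leq C\,\tau^{\delta-1}.
\]
We have $\Sigma G=p^{-1}I$, where $p^{-1}\simeq\omega^\beta$ and $|\nabla(\chi_2^2\Theta/p)|\leq C\chi_2\Theta\omega^{\beta-1}$. We integrate by parts once. Since $B^{ij}\partial_jY+R_3^i$ lies in the range of $\mathbb P$, the derivatives of order $\ell+1$ enter only through $Y'$, which \eqref{coercive} controls. Thus
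\[
\int\chi_2^2\Theta\,\Sigma\nabla^\ell\mathcal V\cdot Y\leq\int\Theta\,\omega^\beta\Big(-c\,\chi_2^2|Y'|^2+C\,(\chi_2|Y'|+\mathcal R)\,\mathcal R\Big)\leq C\,\tau^{\delta-1}.
\]

We add the four estimates, use \eqref{core} and \eqref{zero}, and integrate in time. The result is
\begin{equation}\label{interior}
[z]_{0,\delta}^2+\int\chi_2^2\,\Theta\,\Sigma(z)\nabla^\ell z\cdot\nabla^\ell z\leq C_0+C\,T^{\epsilon_1}.
\end{equation}

\subsection{Estimates near the wall}

In $\Omega_{3d}$ we have $Z=z$, $Z(0)=0$ and $\|Z(t)\|_{H^\ell(\Omega_{3d})}\leq C$. Moreover $|Z|\leq CT$ there, by \eqref{sup}. Write $\ell=2m+1$.

By \eqref{symm}, each derivative $\partial_t^i\nabla^jZ$ with $(i,j)\neq(0,0)$ is a sum of products of spatial derivatives of $Z$, of total order between $1$ and $2i+j$, with coefficients smooth in $Z$. This has two consequences in $\Omega_{3d}$. First, all derivatives of $Z$ vanish at $t=0$. Second, a product of space-time derivatives, each of parabolic order at most $\ell$ and together of order at most $\ell+1$, is bounded in $L^\infty(0,t_1;L^2)$.

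Take a smooth $\chi_3$ with $\chi_3=1$ in $\Omega_d$ and $\chi_3=0$ outside $\Omega_{2d}$. By \eqref{normal}, $\tilde u=\chi_3u$ satisfies the boundary conditions and
\[
\partial_t\tilde u-\mathcal M(0)\nabla^2\tilde u=\tilde f:=(\mathcal M(Z)-\mathcal M(0))\nabla^2\tilde u+\tilde{\mathcal F}.
\]
The term $\tilde{\mathcal F}$ is of first order in $Z$ and vanishes outside $\Omega_{2d}$. We differentiate $\tilde f$ up to parabolic order $2m$. Apart from the terms in which every derivative falls on $\nabla^2\tilde u$, all terms are of the type just described. Hence
\[
\|\tilde f\|_{W_2^{2m,m}(Q_{t_1})}\leq CT\,\|\tilde u\|_{W_2^{2m+2,m+1}(Q_{t_1})}+C\,T^{1/2}.
\]
After a constant change of basis for $q$, the operator on the left consists of heat operators with Neumann conditions and of the parabolic Lam\'e operator with Dirichlet conditions. Since $\tilde u$ vanishes to infinite order at $t=0$, the energy estimate for $\partial_t^m\tilde u$ and elliptic regularity give
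\[
\|\tilde u\|_{W_2^{2m+2,m+1}(Q_{t_1})}+\sup_{t\leq t_1}\|\tilde u(t)\|_{H^\ell}\leq C\,\|\tilde f\|_{W_2^{2m,m}(Q_{t_1})},
\]
with a constant independent of $t_1\leq1$. For small $T$, the left-hand side is therefore at most $CT^{1/2}$.

The function $\tilde\sigma=\chi_3\sigma$ has zero initial value and solves
\[
\partial_t\tilde\sigma+v\cdot\nabla\tilde\sigma=-\divv(\chi_3v)+(1+\sigma)\,v\cdot\nabla\chi_3.
\]
The right-hand side has norm at most $CT$ in $L^1(0,t_1;H^\ell)$. The velocity vanishes on $\partial\Omega$ and is bounded in $H^\ell(\Omega_{3d})$. The $H^\ell$ estimate for the transport equation thus gives $\|\tilde\sigma(t)\|_{H^\ell}\leq CT$. Returning to the variable $Z$, we conclude that
\begin{equation}\label{wall}
\|z(t)\|_{H^\ell(\Omega_d)}\leq C\,T^{1/2}.
\end{equation}

We can now finish the proof of Proposition \ref{bootstrap}. By \eqref{sup}, the matrix $\Sigma(z)$ has a positive lower bound independent of $K$. So \eqref{interior}, \eqref{wall} and \eqref{interp} yield
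\[
\|z\|_{\ell,\delta}^2\leq C_0+C\,T^{\epsilon_1}.
\]
We choose $K=2(C_0+1)^{1/2}$, and then $T_0$ small. \qed

\section{Topological argument and proof of the theorem on implosion}\label{final}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $T\leq T_0$ and $\mathbb B=\{\zeta_0\in X_u:|\zeta_0|_u\leq T^{\delta_2}\}$. By the choice of $K$, \eqref{boot} holds at $t=0$ for every $\zeta_0\in\mathbb B$. Let $t_*(\zeta_0)$ be the supremum of the times $t_1<T$ such that the solution with data \eqref{data} exists and satisfies \eqref{boot} on $[0,t_1]$.

Suppose that $t_*(\zeta_0)<T$ for every $\zeta_0\in\mathbb B$. Up to the time $t_*$, the first bound in \eqref{boot} controls $Z$ in $C^2(\overline\Omega)$. By Lemma \ref{local}, the solution continues beyond $t_*$. By Proposition \ref{bootstrap}, the first inequality in \eqref{boot} is strict at $t_*$. So the second is an equality at $t_*$, it is strict before $t_*$, and it fails immediately afterwards. Together with Lemma \ref{local}(b), this shows that $t_*$ is continuous on $\mathbb B$. It vanishes on $\partial\mathbb B$. Therefore
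\[
\zeta_0\mapsto\big((T/\tau)^{\delta_2}\,\Pi\zeta\big)\big|_{t=t_*(\zeta_0)}
\]
is a continuous retraction of $\mathbb B$ onto $\partial\mathbb B$, contrary to Brouwer's theorem.

Hence $t_*(\zeta_0)=T$ for some $\zeta_0$. The corresponding solution is smooth on $\overline\Omega\times[0,T[$, and $|z|\leq C\omega^\delta$ by \eqref{sob}. By \eqref{boyle},
\[
\rho=e^{\bar\phi}\,\nabla h^*(\mu^\infty+z^\mu),\qquad v=\bar v+z^v.
\]
These formulas and \eqref{background} give (b) and (c). At $t=0$ we have $\bar Z=0$ and $z=Z^\circ$ outside $B_{2r}$. Inside $B_{2r}$ we have $|z|\leq1$, $|\bar v|\leq\sup|U|$ and, by \eqref{decay}, $\bar\phi\leq\beta\ln(r/|x|)+C_*$. This proves (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CORO}]
(a) Smooth positive pairs $(\rho^\circ,v^\circ)$ equal to $(\rho^\infty,0)$ near $x_0$ and near $\partial\Omega$ are dense in the set under consideration. Since $2\beta<3$, Theorem \ref{MAIN}(a) shows that the modified data differ from $(\rho^\circ,v^\circ)$ by $O(r^{3/2})$ in $L^2$. Both $r$ and $T$ can be taken arbitrarily small.

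(b) Apply Theorem \ref{MAIN} to two ideal gases with $\pi=1^N$ and a constant admissible $M$. Then $p=\varrho$, and $(\varrho,v)$ solves the equations for one gas.

(c) After the normalisation of time, $\pi=1^N$. Take $(\varrho,v)$ from (b) and put $\rho=\varrho\,\rho^\infty/\varrho^\infty$. Then $\mu=\mu^\infty+\ln(\varrho/\varrho^\infty)\,1^N$. All fluxes $J^i$ vanish for any $M$ with kernel $\R\,1^N$, so $(\rho,v)$ solves \eqref{mass}--\eqref{bc}.
\end{proof}

\appendix

\section{Examples of free energies and mobilities}\label{examples}

Let $m_i>0$ be the molecular masses, $n_i=\rho_i/m_i$, $n=\sum_in_i$, and let $\theta$ be the temperature.

1. For ideal gases, $h=k_B\theta\sum_in_i\ln(n_i/n^{\rm ref})$ and $p=k_B\theta\,n$. Thus (H1) holds with $\pi_i=k_B\theta/m_i$. Adding to $h$ an excess energy that is homogeneous of degree one does not change $p$. So non-ideal mixing is allowed, as long as the convexity requirements in (H1) persist.

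2. The Maxwell--Stefan equations with friction coefficients $f_{ij}=f_{ji}>0$ read
\[
\sum_{j\neq i}f_{ij}\,(\rho_jJ^i-\rho_iJ^j)=-\rho_i\Big(\nabla\mu_i-\sum_j\frac{\rho_j}\varrho\nabla\mu_j\Big),\qquad\sum_iJ^i=0.
\]
Their solution has the form \eqref{closure}, with $M$ smooth, symmetric and positive semi-definite with kernel $\R\,1^N$; see \cite{Gio,BD2}. If the $f_{ij}$ are constant, or depend smoothly on the composition only, both sides are homogeneous of degree one in $\rho$. Then (H2) holds. The binary diffusivities $D_{ij}$ are defined by $f_{ij}\rho_i\rho_j=p\,n_in_j/(n^2D_{ij})$. For ideal gases, constant $f_{ij}$ thus corresponds to $D_{ij}\propto1/p$.

3. Every constant Onsager matrix with kernel $\R\,1^N$ satisfies (H2).

\section{Proof of Lemma \ref{taylor}}\label{taylorproof}

For $j\geq1$, the function $d_j=(\kappa^2-1-j)/(\kappa^2-\kappa+1)$ increases with $\kappa\in[\sqrt7,\sqrt8]$. Its values at the endpoints, together with \eqref{ranges}, give the columns for $d_j$ and $c_j$ in the table below. Also $0.406\leq\alpha\leq0.419$, $c_7\leq1.304$ and $0.438\leq s_1\leq0.494$. Since $0.933\leq d_1\leq0.973$, we have
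\[
0.45\leq u_1\leq0.53.
\]
Put $r_j=u_j/u_{j-1}=s_j/(d_ju_{j-1})$. We claim the following bounds.
\[
\begin{array}{c|c|c|c|c}
j&d_j&c_j&s_j/u_{j-1}&r_j\\\hline
2&[0.747,\,0.811]&[0.282,\,0.369]&[0.897,\,1.11]&[1.1,\,1.49]\\
3&[0.560,\,0.649]&[0.444,\,0.556]&[0.699,\,1.40]&[1.07,\,2.5]\\
4&[0.373,\,0.487]&[0.606,\,0.743]&[1.33,\,2.58]&[2.7,\,7]\\
5&[0.186,\,0.325]&[0.768,\,0.930]&[2.06,\,3.87]&[6.3,\,21]\\
6&[0,\,0.163]&\leq1.117&\geq2.48&\geq15
\end{array}
\]
The entry for $r_6$ refers to $\Lambda>6$. The last two columns are obtained row by row from the following consequences of \eqref{expansion}:
\begin{align*}
s_2/u_1&=2u_1+\alpha^2/u_1-c_2,\\
s_3/u_2&=\big(5-\tfrac3{2r_2}\big)u_1-\tfrac\alpha{r_2}-c_3,\\
s_4/u_3&=6u_1-c_4+\tfrac1{r_3}\Big[\big(3r_2-4+\tfrac1{4r_2}\big)u_1-\alpha\Big],\\
s_5/u_4&=7u_1-c_5+\tfrac1{r_4}\Big[(7r_2-5)u_1-\alpha-\tfrac{5r_2-1}{2r_3}\,u_1\Big],\\
s_6&=(8u_1-c_6)\,u_5+\Big[(8u_2-6u_1-\alpha)\,u_4+(4u_3-6u_2)\,u_3+\tfrac14V_4\Big].
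\end{align*}
The first two expressions are monotone in each variable on the relevant ranges, so it suffices to insert endpoints. The bracket in the third line lies in $[-0.67,0]$, and the one in the fourth line lies in $[-0.42,2.48]$. The last bracket is at least $u_2u_4-2u_2u_3\geq0$.

In particular $s_6>0$. For $\Lambda>6$ we record that
\begin{equation}\label{facts}
u_3\leq2,\qquad u_5\leq300,\qquad u_4^2\leq1.12\,u_3u_5,\qquad u_6\geq15\,u_5.
\end{equation}

We have $P_6'(0)>0$. Since $u_1\leq0.85\,u_3$ and $u_5\geq17\,u_3$,
\[
P_6'(-\tfrac14)\leq u_1+\tfrac3{16}u_3+\big(\tfrac5{256}-\tfrac{90}{1024}\big)u_5<0.
\]
Let $\xi_1\in]-\frac14,0[$ be the largest negative zero of $P_6'$. From now on $\xi=-\vartheta\in[\xi_1,0]$. Then $P_6<a$ for $\vartheta>0$. Moreover,
\[
P_6=a-u_1\vartheta+\vartheta^2(u_2-u_3\vartheta)+\vartheta^4(u_4-u_5\vartheta+u_6\vartheta^2)\geq a-\tfrac14u_1>0,
\]
because $r_3\leq4$ and $r_5\leq4r_6$.

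Collecting the terms of degree at least $7$ in \eqref{expansion}, we find $\mathcal N[P_6]=\xi^7(u_6I_1+I_2)$, where
\begin{align*}
I_1&=\sum_{i=1}^52H_{6+i}\,u_i\,\xi^{i-1}+H_{12}\,u_6\,\xi^5-c_7+\alpha\vartheta,\\
I_2&=2(u_2u_5+u_3u_4)H_7-(2u_3u_5+u_4^2)H_8\,\vartheta+2u_4u_5H_9\,\vartheta^2-u_5^2H_{10}\,\vartheta^3\\
&\qquad-\big(\tfrac72+\tfrac\vartheta4\big)V_6+\tfrac14V_5-\alpha u_5.
\end{align*}
The inequality $P_6'(\xi)\geq0$ means that $6u_6\xi^5\geq-\sum_{i\leq5}i\,u_i\xi^{i-1}$. Hence
\[
I_1\geq\sum_{i=1}^5\gamma_i\,u_i\,(-\vartheta)^{i-1}-c_7,\qquad\gamma_i=8-\tfrac i6+\big(7-\tfrac i{12}\big)\vartheta+\big(\tfrac12-\tfrac i{24}\big)\vartheta^2.
\]
The $\gamma_i$ are positive and decrease with $i$. So the first two terms of the sum add up to at least $7.8\cdot0.45\cdot(1-1.49/4)\geq2.2$. By \eqref{facts}, $u_4\vartheta\leq0.53\,(u_3+u_5\vartheta^2)$, while $\gamma_5-0.53\,\gamma_4\geq3.2$. Thus
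\[
I_1\geq0.89+3.2\,(u_3\vartheta^2+u_5\vartheta^4).
\]
In $I_2$ we have $V_6=2u_1u_5+2u_2u_4+u_3^2$. The first term of $I_2$ is at least $9(u_2u_5+u_3u_4)$. This dominates $3.6\,V_6+\alpha u_5$, because $u_2\geq u_1\geq0.45$, $u_3\geq u_2$ and $u_4\geq2u_3$. Using $H_8\leq6.15$, $H_{10}\leq7.4$ and \eqref{facts}, we obtain
\[
I_2\geq-u_6\,(1.3\,u_3\vartheta+0.5\,u_5\vartheta^3).
\]
Finally, $1.3\,\vartheta-3.2\,\vartheta^2\leq0.133$ and $0.5\,\vartheta^3-3.2\,\vartheta^4\leq0.00021$ for all $\vartheta\geq0$. Therefore
\[
I_1+I_2/u_6\geq0.89-0.133\cdot2-0.00021\cdot300>0.5.
\]
For $\vartheta>0$ this gives $\mathcal N[P_6]<0$. For $\vartheta=0$ it gives $s_7>0$. \qed

\section{Proof of Lemma \ref{local}}\label{localproof}

We first show that a solution of class $\mathcal X_{t_1}$ is smooth, with bounds that depend only on its norm in $\mathcal X_{t_1}$, on $t_1$ and on the data. Write $\mathcal C^\gamma=C^{\gamma,\gamma/2}(\overline{Q_{t_1}})$ and $\alpha=1/6$. By embedding, the statement
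\[
u\in\mathcal C^{j+1+\alpha},\qquad\sigma\in\mathcal C^{j+\alpha}
\]
holds for $j=0$. Assume it for some $j\geq0$.

Write $\mathcal F=\mathcal F_0+\mathcal F_1\nabla\sigma$. The coefficients $\mathcal M$, $\mathcal F_0$, $\mathcal F_1$, evaluated on the given solution, belong to $\mathcal C^{j+\alpha}$. We freeze them, together with the transport velocity $v$, and consider the linear system
\begin{equation}\label{frozen}
\partial_t\hat\sigma+v\cdot\nabla\hat\sigma=-\divv\hat v,\qquad\partial_t\hat u-\mathcal M\nabla^2\hat u=\mathcal F_0+\mathcal F_1\nabla\hat\sigma
\end{equation}
for $\hat\sigma$ and $\hat u=(\hat q,\hat v)$, with the original initial and boundary conditions.

Let $\mathcal A\subset\mathcal C^{j+2+\alpha}$ be the affine space of functions whose time derivatives at $t=0$ are those computed from \eqref{normal} and the data. These derivatives vanish near $\partial\Omega$. Given $\hat u\in\mathcal A$, we solve the first equation of \eqref{frozen} along the characteristics of $v$, which stay in $\overline\Omega$. We insert the result into the second equation, whose compatibility conditions then hold. Schauder theory for parabolic systems (\cite{Sol}, \cite[Chapter VII]{LSU}) yields a solution $\mathcal K\hat u\in\mathcal A$.

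Let $\|\cdot\|_t$ be the norm of $C^{j+2+\alpha,(j+2+\alpha)/2}(\overline{Q_t})$. Consider the difference $\hat u$ of two elements of $\mathcal A$, and the corresponding difference $\hat\sigma$. The transport estimate gives
\[
\|\hat\sigma(t)\|_{C^{j+1+\alpha}(\overline\Omega)}\leq C\int_0^t\|\hat u\|_{t'}\,dt'.
\]
The time regularity of $\nabla\hat\sigma$ required in $\mathcal C^{j+\alpha}$ follows from this bound and from the transport equation. It involves, in addition, only derivatives of $\hat u$ of parabolic order at most $j+2$ in norms weaker than $\|\hat u\|_t$. By interpolation, these are bounded by $\epsilon\|\hat u\|_t+C_\epsilon\int_0^t\|\hat u\|_{t'}\,dt'$. The Schauder constant is independent of $t\leq t_1$, because differences extend by zero to negative times. So differences satisfy
\[
\|\mathcal K\hat u_1-\mathcal K\hat u_2\|_t\leq\tfrac12\|\hat u_1-\hat u_2\|_t+C\int_0^t\|\hat u_1-\hat u_2\|_{t'}\,dt'.
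\]
Thus $\mathcal K$ is a contraction for the norm $\sup_te^{-C't}\|\cdot\|_t$ when $C'$ is large. Its fixed point solves \eqref{frozen}, with $\hat u\in\mathcal C^{j+2+\alpha}$ and $\hat\sigma\in\mathcal C^{j+1+\alpha}$.

The system \eqref{frozen} has at most one solution in $\mathcal X_{t_1}$. Indeed, a difference of two solutions obeys
\[
\|\hat\sigma(t)\|_{W^{1,6}}\leq C\|\hat u\|_{W^{2,1}_6(Q_t)}\leq C\|\nabla\hat\sigma\|_{L^6(Q_t)},
\]
and Gronwall's lemma applies. Hence $(\hat\sigma,\hat u)=(\sigma,u)$, which completes the induction.

A bound for $Z(t)$ in $C^2(\overline\Omega)$ controls the norms on which the existence time of \cite{BD} depends. This proves the rest of (a).

For (b), take the time step $t_0$ of \cite{BD} that corresponds to the bound $1+\sup_{t\leq t_1}\|Z(t)\|_{C^2}$. On the first step, the approximating solutions are bounded in $\mathcal X_{t_0}$, hence in $C^\infty$. By compactness and uniqueness they converge to $Z$. In particular they eventually satisfy the same bound at the end of the step, and the argument can be repeated until $t_1$ is reached. \qed

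\begin{thebibliography}{99}

\bibitem{Bo1} D. Bothe, Global strong solutions for the ternary Maxwell--Stefan diffusion system, arXiv:2610.00162 (2026).

\bibitem{Bo2} D. Bothe, Global strong solutions for Maxwell--Stefan diffusion with additive friction coefficients, arXiv:2609.06732 (2026).

\bibitem{BDr} D. Bothe, W. Dreyer, Continuum thermodynamics of chemically reacting fluid mixtures, Acta Mech. 226 (2015), 1757--1805.

\bibitem{BD} D. Bothe, P.-E. Druet, Mass transport in multicomponent compressible fluids: Local and global well-posedness in classes of strong solutions for general class-one models, Nonlinear Anal. 210 (2021), 112389. Statements are numbered as in the arXiv version of January 2020.

\bibitem{BD2} D. Bothe, P.-E. Druet, On the structure of continuum thermodynamical diffusion fluxes -- a novel closure scheme and its relation to the Maxwell--Stefan and the Fick--Onsager approach, Int. J. Eng. Sci. 184 (2023), 103818.

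\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, arXiv:2208.09445.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$, arXiv:2310.05325.

\bibitem{CLZ} G.-Q. Chen, L. Liu, S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations, arXiv:2603.10141 (2026).

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, V. Vicol, Vorticity blowup in 2D compressible Euler equations, arXiv:2407.06455.

\bibitem{DDGG} W. Dreyer, P.-E. Druet, P. Gajewski, C. Guhlke, Analysis of improved Nernst--Planck--Poisson models of compressible isothermal electrolytes, Z. Angew. Math. Phys. 71 (2020), 119.

\bibitem{Dr} P.-E. Druet, A theory of generalised solutions for ideal gas mixtures with Maxwell--Stefan diffusion, Discrete Contin. Dyn. Syst. Ser. S 14 (2021), 4035--4067.

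\bibitem{Gio} V. Giovangigli, \emph{Multicomponent Flow Modeling}, Birkh\"auser, 1999.

\bibitem{GH} Y. Gu, X. Huang, Implosion for the three-dimensional full compressible Navier--Stokes equations, arXiv:2612.07259 (2026).

\bibitem{Hil} E. Hille, \emph{Ordinary Differential Equations in the Complex Domain}, Wiley, 1976.

\bibitem{JT} H. K. Jenssen, C. Tsikkou, Multi-d isothermal Euler flow: existence of unbounded radial similarity solutions, arXiv:1904.06537.

\bibitem{KS} S. Kawashima, Y. Shizuta, On the normal form of the symmetric hyperbolic-parabolic systems associated with the conservation laws, T\^ohoku Math. J. 40 (1988), 449--464.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{MRRS1} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I: smooth self-similar inviscid profiles, Ann. of Math. 196 (2022), 567--778.

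\bibitem{MRRS2} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II: singularity formation, Ann. of Math. 196 (2022), 779--889.

\bibitem{PSZ} T. Piasecki, Y. Shibata, E. Zatorska, On the isothermal compressible multi-component mixture flow: the local existence and maximal $L_p$--$L_q$ regularity of solutions, Nonlinear Anal. 189 (2019), 111571.

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang, Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases, arXiv:2501.15701.

\bibitem{Sol} V. A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, Proc. Steklov Inst. Math. 83 (1965).

\bibitem{Xin} Z. Xin, Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density, Comm. Pure Appl. Math. 51 (1998), 229--240.

\end{thebibliography}

\end{document}
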